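\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Lo}{\mathfrak L_\omega}
\newcommand{\fC}{\mathfrak C}
\newcommand{\D}{\mathrm D}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1.}}

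\begin{document}

\title[KAM tori under the optimal arithmetic condition]{A parameterization method for invariant tori of partially integrable Hamiltonian systems under the optimal arithmetic condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the frequencies $\omega\in\RR^d$ for which the analytic a-posteriori KAM theorem holds, and the size of the invariance error that it tolerates. The setting is that of Hamiltonian systems with $n$ degrees of freedom and $n-d$ first integrals in involution. We attach to $\omega$ a function $\cW_\omega$ that takes into account the directions of the near-resonances as well as their sizes. If $\cW_\omega(\alpha)\le\delta$, an error of order $\alpha^2\delta$ can be corrected with a loss of analyticity of order $\delta$, and this is sharp for every $\omega$, up to constants. For Diophantine vectors it gives the threshold $\gamma^2\delta^{2\tau+1}$ of Figueras and Haro. The condition $\cW_\omega(0^+)=0$ is necessary and sufficient for persistence with arbitrarily small loss of analyticity, and also for the convergence of the Lindstedt series of all analytic potentials. It is Bruno's condition if $d=2$, and it is strictly weaker if $d\ge3$.
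\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which quasi-periodic motions of an analytic Hamiltonian system survive a perturbation, and how small the perturbation must be, are two questions that go back to Kolmogorov \cite{Kol}, Arnold \cite{Arn} and Moser \cite{Mos}. Both answers depend on the small divisors $k\cdot\omega$, $k\in\ZZ^d$, of the frequency vector $\omega$.

The parameterization method \cite{LGJV} puts these questions in a-posteriori form: given a torus that is invariant up to an error $\ep$ in a complex strip of width $\rho$, one looks for an invariant torus nearby. For Diophantine $\omega$ of type $(\gamma,\tau)$, the original method requires $\ep\ll\gamma^4\rho^{4\tau}$, and so does its extension to systems with first integrals by Haro and Luque \cite{HL}. Villanueva \cite{Vil} reached $\ep\ll\gamma^2\rho^{2\tau+1}$. Figueras and Haro \cite{FH} obtained this threshold in the presence of first integrals and for non-canonical symplectic forms.

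Our goal is to extend the theorem of \cite{FH} to its whole range of frequencies, with the right threshold for each of them. We define an arithmetic function $\cW_\omega$, and show in Theorem~\ref{thm:KAM} that the quantity $\gamma\delta^\tau$ in \cite{FH} can be replaced by any $\alpha$ with $\cW_\omega(\alpha)\le\delta$. Theorem~\ref{thm:sharp} shows that this cannot be improved for any $\omega$, except for constants. We call $\omega$ a \emph{convex Bruno} vector if $\cW_\omega(\alpha)\to0$ as $\alpha\to0$. By Theorem~\ref{thm:iff}, these are exactly the frequencies whose tori persist with arbitrarily small loss of analyticity on every convex tube, and exactly those whose tori persist analytically in the perturbation parameter. By Theorem~\ref{thm:Bruno}, for $d\ge3$ they form a class strictly larger than Bruno's.

To our knowledge, the weakest hypothesis available so far for Lagrangian tori was Bruno's condition \cite{Bru}; see R\"ussmann \cite{Rus} and Bounemoura and Fischler \cite{BF}. It is optimal for two frequencies. Gentile \cite{Gen2} proved this for invariant curves that depend analytically on the parameter, and Bounemoura \cite{Bou} proved it without that requirement, using Yoccoz's theorem \cite{Yoc}. For $d\ge3$ the known obstructions \cite{Bes,Bou} require exponentially small divisors, and whether Bruno's condition can be weakened is asked in \cite[\S12.1]{Gen1}. The closest result to ours is due to Argentieri and Corsi \cite{AC}, who gave a sufficient condition weaker than Bruno's for linearizing diffeomorphisms of the torus. The idea of letting the loss of analyticity depend on the direction appears there. We have not compared their class of vectors with ours. The recent paper \cite{CLGMM} describes the optimal condition for $d\ge3$ as largely open.

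The existence proof keeps the geometric construction of \cite{FH} and, as in \cite{Vil}, follows the defect of isotropy as a separate error. The cohomological equations are solved only approximately, and the near-resonant modes are made small by shrinking the domain, in the spirit of \cite{Koch,Pos}. Our domains are tubes over convex sets, and it suffices to cut caps off these sets in the resonant directions. Disjoint caps do not add up their depths, which is why Bruno's series may diverge. For the converse we use potentials whose Lindstedt series have positive coefficients, as Davie \cite{Dav} did for the semistandard map. The main new point is a rounding argument that recovers the convex sets from these coefficients.

Two limitations should be stated. Unlike \cite{FH}, we do not give numerical values for the constants. Also, if $d\ge3$ and $\omega$ is not convex Bruno, we prove that the two forms of persistence above fail, but we do not prove that some small real perturbation has no analytic torus of frequency $\omega$ at all.

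Section~\ref{sec:setting} contains the definitions and the statements. The KAM theorem is proved in Section~\ref{sec:KAM} and its optimality in Section~\ref{sec:opt}. Section~\ref{sec:Bruno} compares our condition with Bruno's. Appendix~\ref{app} contains a lemma on concave functions.

\section{The setting and the main theorems}\label{sec:setting}

We fix the notation in Subsection~\ref{ss:not}, recall the geometric framework of \cite{FH} in Subsection~\ref{ss:geo}, and introduce the arithmetic condition in Subsection~\ref{ss:arith}. The results are stated in Subsections~\ref{ss:KAM} and~\ref{ss:opt}.

\subsection{Basic notation}\label{ss:not}

Let $2\le d\le n$ and $\TT^d=\RR^d/2\pi\ZZ^d$. We write $|\cdot|$ for the maximum norm and the induced operator norms, and $|\cdot|_1$, $|\cdot|_2$ for the sum and Euclidean norms. A periodic function $f$ has Fourier coefficients $\hat f_k$ and average $\aver f$, and $\Lo f=-\D f\,\omega$. The vector $\omega$ is \emph{ergodic} if $k\cdot\omega\ne0$ for all $k\in\ZZ^d\setminus\{0\}$.

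A \emph{body} is a compact convex set $C=-C\subset\RR^d$ with nonempty interior. Its support function $s_C(k)=\max_{y\in C}k\cdot y$ is a norm, and every norm arises in this way. For $t\ge0$ we abbreviate $C+[-t,t]^d$ to $C+t$, so that $s_{C+t}=s_C+t|\cdot|_1$. The \emph{tube} over $C$ is the set of $\theta\in\CC^d/2\pi\ZZ^d$ with $\operatorname{Im}\theta$ in the interior of $C$. The words ``on $C$'' mean ``on the tube over $C$'', and $\norm f_C$ is the supremum norm there. For the strip $C=[-\rho,\rho]^d$ we write $\norm f_\rho$. Holomorphic functions satisfy
\begin{equation}\label{eq:Cauchy}
|\hat f_k|\le \ee^{-s_C(k)}\norm f_C,\qquad \norm{\D f}_C\le\frac dt\norm f_{C+t}.
\end{equation}

\subsection{Hamiltonian systems, invariant tori and adapted frames}\label{ss:geo}

The phase space is an open set $\cU\subset\CC^{2n}$, some of whose coordinates may be angles. All objects are holomorphic, and we call them \emph{real} if they commute with complex conjugation. We are given an exact symplectic form, with matrix $\Omega=(\D A)^\top-\D A$, and matrices $G=G^\top$ and $J$ compatible with it:
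\[
J^2=-I,\qquad J^\top\Omega=-\Omega J=G.
\]
The Hamiltonian $h$ and the components of $p:\cU\to\CC^{n-d}$ are in involution. Their vector fields are $X_h=\Omega^{-1}(\D h)^\top$ and the columns of $X_p=\Omega^{-1}(\D p)^\top$. The joint flow $\Phi_s$, $s\in\CC^{n-d}$, of these columns preserves $\Omega$, $X_h$ and $X_p$. If $d=n$, then $p$ and $\Phi$ are absent.

For a map $K$ from a tube to $\cU$, the \emph{invariance error} is
\[
E=X_h\circ K+\Lo K.
\]
If $E=0$, then $K$ parameterizes an invariant torus with frequency $\omega$. From now on, functions on $\cU$ are evaluated at $K$ unless we indicate otherwise. The tangent and normal frames and the torsion are
\begin{gather*}
L=(\D K\ \ X_p),\qquad B=(L^\top GL)^{-1},\qquad N=JLB,\\
T=N^\top T_hN,\qquad T_h=\Omega\,(\D X_h+\D J[X_h]J+J\,\D X_h\,J).
\end{gather*}
The two components of the error and the defect of isotropy are
\[
\eta^L=-N^\top\Omega E,\qquad \eta^N=L^\top\Omega E,\qquad \Omega_L=L^\top\Omega L.
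\]

\subsection{The arithmetic condition}\label{ss:arith}

For $a>0$ let
\[
Z_\omega(a)=\{k\in\ZZ^d\setminus\{0\}:|k\cdot\omega|<a\},\qquad Q_\omega(a)=\min_{k\in Z_\omega(a)}|k|_1 .
\]

\begin{definition}
A \emph{chain} for $(\omega,\alpha)$ is a sequence of seminorms $q_0\ge q_1\ge\cdots$ on $\RR^d$ such that
\[
q_m(k)-q_{m+1}(k)\ge1\qquad\text{for all } m\ge0,\ k\in Z_\omega(2^{-m}\alpha).
\]
Its \emph{width} is the least $w$ with $q_0\le w|\cdot|_1$. We denote by $\cW_\omega(\alpha)\in(0,\infty]$ the infimum of the widths of all chains. The vector $\omega$ is \emph{convex Bruno} if $\lim_{\alpha\to0}\cW_\omega(\alpha)=0$.
\end{definition}

The function $\cW_\omega$ is nondecreasing. A finite infimum is attained, by the Arzel\`a--Ascoli theorem and a diagonal argument.

\begin{lemma}\label{lem:W}
For all $\omega$ and $\alpha$,
\begin{equation}\label{eq:WQ}
\cW_\omega(\alpha)\le\cW_\omega(\alpha/2)+\frac1{Q_\omega(\alpha)},\qquad
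\cW_\omega(\alpha)\le\sum_{m\ge0}\frac1{Q_\omega(2^{-m}\alpha)}.
\end{equation}
If $\cW_\omega(\alpha)\le\delta$, then for $k\ne0$ and $0<t\le\delta$, with $c_d$ depending only on $d$,
\begin{equation}\label{eq:div}
|k\cdot\omega|\ge2^{-\lfloor\delta|k|_1\rfloor}\alpha,\qquad
\sum_{l\in Z_\omega(\alpha/2)}\ee^{-t|l|_1}\le c_d\,(\delta/t)^d .
\end{equation}
\end{lemma}

\begin{proof}
For the first bound in \eqref{eq:WQ}, put $q_0+|\cdot|_1/Q_\omega(\alpha)$ in front of a chain for $\alpha/2$. For the second, take $q_m=|\cdot|_1\sum_{i\ge m}1/Q_\omega(2^{-i}\alpha)$.

Now take a chain of width at most $\delta$. If $k\in Z_\omega(2^{-m}\alpha)$, then $m+1\le q_0(k)-q_{m+1}(k)\le\delta|k|_1$. This gives the first bound in \eqref{eq:div}. Two distinct elements of $Z_\omega(\alpha/2)$ differ by an element of $Z_\omega(\alpha)$, so they are at least $1/\delta$ apart. This gives the second.
\end{proof}

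\subsection{The KAM theorem}\label{ss:KAM}

\begin{theorem}[KAM theorem]\label{thm:KAM}
Let $\omega\in\RR^d$ and $\alpha,\delta\in(0,1]$ satisfy $\cW_\omega(\alpha)\le\delta$. Let $C$ be a body and $C^*=C+(d+13)\delta$. Assume the following for some $\sigma\ge1$ and some open set $\cU_0\subset\cU$.
\begin{itemize}
\item[$H_1$] The maps $\Omega,G,J,X_h,X_p,T_h$, their first derivatives, and $\D^2X_h$ are bounded by $\sigma$ on $\cU$. The flow $\Phi$ maps $\{|s|<\delta/\sigma\}\times\cU_0$ into $\cU$, with $|\D_z\Phi|\le\sigma$.
\item[$H_2$] $K$ maps the tube over $C^*$ into $\cU_0$, at distance at least $\delta/\sigma$ from $\partial\cU_0$, and $\norm{\D K}_{C^*}$, $\norm B_{C^*}$, $|\aver T^{-1}|$ are at most $\sigma$.
\end{itemize}
There is a constant $\fC$, depending only on $n$ and $\sigma$, such that if
\begin{equation}\label{eq:small}
\mu:=\frac1{\alpha\delta}\max\Big\{\norm{\eta^L}_{C^*},\ \frac1\alpha\norm{\eta^N}_{C^*}\Big\}\le\frac1{\fC},
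\end{equation}
then there is a map $K_\infty$ from the tube over $C$ to $\cU_0$ with $X_h\circ K_\infty+\Lo K_\infty=0$, and
\begin{gather*}
\norm{K_\infty-K}_C\le\fC\mu\delta,\\
\norm{\D K_\infty-\D K}_C,\ \norm{B_\infty-B}_C,\ \norm{N_\infty-N}_C,\ |\aver{T_\infty}^{-1}-\aver T^{-1}|\le\fC\mu .
\end{gather*}
If the data are real, so is $K_\infty$. If $h$ and $K$ depend holomorphically on a parameter and satisfy the hypotheses uniformly, then $K_\infty$ depends holomorphically on it.
\end{theorem}

\begin{remark}
Suppose that $|k\cdot\omega|\ge\gamma|k|_1^{-\tau}$ for all $k\neq0$. Then $Q_\omega(a)\ge(\gamma/a)^{1/\tau}$, so by \eqref{eq:WQ} we have $\cW_\omega(\alpha)\le\delta$ for $\alpha=(1-2^{-1/\tau})^\tau\gamma\delta^\tau$. With $C=[-\rho_\infty,\rho_\infty]^d$ we recover the main theorem of \cite{FH}, apart from the values of the constants.
\end{remark}

\begin{remark}
The Reduction lemma of \cite{FH} only requires $\omega$ to be ergodic. Hence $K_\infty$ generates $n$-dimensional invariant cylinders, or Lagrangian tori if $p$ induces a torus action, exactly as in that paper.
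\end{remark}

\subsection{The optimality theorems}\label{ss:opt}

It is enough to test the theorem on the Hamiltonians $h=\frac12y\cdot y+V(x)$ on $\TT^d\times\RR^d$. The torus $(\id+u,\omega-\Lo u)$ is invariant if and only if
\begin{equation}\label{eq:u}
\Lo^2u+\nabla V\circ(\id+u)=0 .
\end{equation}
For ergodic $\omega$, the \emph{Lindstedt series} $\sum_{j\ge1}\ep^ju_j[V]$ is obtained by solving \eqref{eq:u} for the potential $\ep V$, order by order, in the nonzero Fourier modes, with $\aver{u_j}=0$. On trigonometric polynomials $V$, each $u_j[V]$ is well defined and is a homogeneous polynomial of degree $j$ in $V$. Consider the following properties of $\omega$.
\begin{itemize}
\item $P_1(\alpha,\delta)$: for every real trigonometric polynomial $V$ with $\norm{\nabla V}_\delta\le\alpha^2\delta$, one has $|u_j[V]|\le\delta$ on $\TT^d$ for all $j$.
\item $P_2(\alpha,\delta)$: for every body $C$ and every real trigonometric polynomial $V$ with $\norm{\nabla V}_{C+\delta}\le\alpha^2\delta$, equation \eqref{eq:u} has a real solution with $\norm u_C\le\delta$.
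\end{itemize}

\begin{theorem}[Sharpness of the threshold]\label{thm:sharp}
There is $c$, depending only on $d$, such that for all ergodic $\omega$, $\alpha>0$, $\delta\in(0,1]$ and $i=1,2$,
\[
\cW_\omega(c\alpha)\le\delta/c\quad\Longrightarrow\quad P_i(\alpha,\delta)\quad\Longrightarrow\quad\cW_\omega(\alpha/c)\le c\delta .
\]
\end{theorem}

\begin{remark}
In particular, the exponent $2\tau+1$ is optimal. If $|k\cdot\omega|\le2\gamma|k|_1^{-\tau}$ for some $k\ne0$ and $\delta=1/(2c|k|_1)$, then $P_i(\alpha,\delta)$ and \eqref{eq:div} force $\alpha\le c|k\cdot\omega|$. Thus $\alpha^2\delta$ is at most a constant times $\gamma^2\delta^{2\tau+1}$.
\end{remark}

\begin{theorem}[The optimal arithmetic condition]\label{thm:iff}
For ergodic $\omega\in\RR^d$ the following are equivalent.
\begin{itemize}
\item[(i)] $\omega$ is convex Bruno.
\item[(ii)] For every real-analytic $V$, equation \eqref{eq:u} for $\ep V$ has, for small $|\ep|$, a solution $u_\ep(\theta)$ that is real-analytic in $(\ep,\theta)$ and vanishes at $\ep=0$.
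\item[(iii)] For every body $C$ and every $\delta>0$ there is $\ep>0$ such that, for every real trigonometric polynomial $V$ with $\norm{\nabla V}_{C+\delta}\le\ep$, equation \eqref{eq:u} has a real solution with $\norm u_C\le\delta$.
\end{itemize}
\end{theorem}

Recall that an ergodic $\omega$ is a \emph{Bruno vector} if $\sum_{j\ge0}2^{-j}\log\Psi(2^j)<\infty$, where $\Psi(R)=\max_{0<|k|_1\le R}|k\cdot\omega|^{-1}$.

\begin{theorem}[Comparison with Bruno's condition]\label{thm:Bruno}
Every Bruno vector is convex Bruno. For $d=2$ the converse holds. For $d\ge3$ the convex Bruno vectors that are not Bruno are dense in $\RR^d$.
\end{theorem}

\section{Proof of the KAM theorem}\label{sec:KAM}

We first collect the geometric identities and an approximate inverse of $\Lo$. We then estimate one step of the method, and finally iterate it. In this section $c$ and the constants in $O(\cdot)$ depend only on $n$ and $\sigma$.

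Denote the map in $H_2$ by $K_0$. We call $K$ \emph{admissible} on a body $C'\subset C^*$ if $\norm{K-K_0}_{C'}\le\ep_0\delta$ and $\norm{\D K-\D K_0}_{C'}\le\ep_0$. By $H_1$, $H_2$ and Neumann series, we can fix $\ep_0=\ep_0(n,\sigma)$ with the following properties. An admissible $K$ stays at distance at least $\delta/2\sigma$ from $\partial\cU_0$. Its objects $B$, $N$, $T$, $\aver T^{-1}$ are $O(1)$, and they differ from those of $K_0$ by $O(\norm{K-K_0}_{C'}+\norm{\D K-\D K_0}_{C'})$.

\subsection{Some lemmas on the geometry and the small divisors}

For a matrix function $Y$ with $2n$ rows let $\cX_Y=\D X_h\,Y+\Lo Y$. For $\xi$ with values in $\CC^n$ let $\hat\D\xi$ be the $n\times n$ matrix $(\D\xi\ \ 0)$. The next identities are from \cite{FH,HL}. We recall their proofs to make clear that they hold for any $\omega$.

\begin{lemma}\label{lem:geo}
With $P=(L\ \ N)$ one has
\begin{gather}
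P^\top\Omega P=\begin{pmatrix}\Omega_L&-I\\ I&B\Omega_LB\end{pmatrix},\label{eq:sym}\\
\aver{\eta^N}=0,\qquad\aver{\Omega_L}=0,\qquad\Lo\Omega_L=\hat\D\eta^N-(\hat\D\eta^N)^\top,\label{eq:exact}\\
\cX_L=(\D E\ \ \D X_p[E]),\qquad L^\top\Omega\cX_N=-\cX_L^\top\Omega N-L^\top\D\Omega[E]N,\label{eq:red1}\\
N^\top\Omega\cX_N=T+N^\top\Omega\,(\D J[E]L+J\cX_L)B+B\Omega_L\Lo B.\label{eq:red2}
\end{gather}
\end{lemma}

\begin{proof}
Identity \eqref{eq:sym} follows from the compatibility relations. Let $\Theta=\D K^\top\Omega\,\D K$. Then
\[
\eta^N=\begin{pmatrix}\nabla(h\circ K)-\Theta\omega\\ -\Lo(p\circ K)\end{pmatrix},\qquad
\Omega_L=\begin{pmatrix}\Theta&(\D(p\circ K))^\top\\ -\D(p\circ K)&0\end{pmatrix}.
\]
Since $\Theta$ represents an exact form, $\aver\Theta=0$ and $\partial_j\Theta_{il}-\partial_i\Theta_{jl}=\partial_l\Theta_{ij}$. This gives \eqref{eq:exact}.

The formula for $\cX_L$ follows from $\Lo K=E-X_h$ and the fact that $X_h$ commutes with $X_p$. The second formula in \eqref{eq:red1} is obtained by applying $\Lo$ to $L^\top\Omega N=-I$ and using $\D\Omega[X_h]+(\D X_h)^\top\Omega+\Omega\,\D X_h=0$. Finally,
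\[
\Lo N=\D J[E-X_h]LB+J(\cX_L-\D X_h\,L)B+JL\,\Lo B,
\]
and \eqref{eq:red2} follows because $LB=-JN$ and $N^\top\Omega JL=B\Omega_L$.
\end{proof}

If $K$ is admissible and $|\Omega_L|\le1/c$, the matrix \eqref{eq:sym} has a bounded inverse. Writing $w=P(P^\top\Omega P)^{-1}P^\top\Omega w$, we then get
\begin{equation}\label{eq:frame}
|w|\le c\,\big(|L^\top\Omega w|+|N^\top\Omega w|\big),\qquad w\in\CC^{2n}.
\end{equation}

\begin{lemma}\label{lem:aver}
For each $a>0$ there are real linear operators $R_a$, $S_a$, commuting with $\Lo$, such that
\[
\Lo R_af=f-\aver f-S_af,\qquad\norm{R_af}_{C'}\le\frac ca\norm f_{C'},\qquad\norm{S_af}_{C'}\le c\norm f_{C'}
\]
for every body $C'$. Moreover, $\norm{S_af}_{C'}\le\sum_{k\in Z_\omega(a)}|\hat f_k|\,\ee^{s_{C'}(k)}$.
\end{lemma}

\begin{proof}
Fix a real even Schwartz function $\chi$ whose transform $\hat\chi(s)=\int\chi(r)\ee^{\ii sr}dr$ vanishes for $|s|\ge1$ and satisfies $|\hat\chi|\le\hat\chi(0)=1$. Put
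\[
R_af(\theta)=\int_\RR\chi(r)\int_0^{r/a}f(\theta+s\omega)\,ds\,dr,\qquad
S_af(\theta)=\int_\RR\chi(r)f(\theta+r\omega/a)\,dr-\aver f .
\]
The identity and the first two bounds are immediate. The last holds because $S_a$ multiplies $\hat f_k$ by $\hat\chi(k\cdot\omega/a)$ for $k\ne0$.
\end{proof}

We say that $K$ has \emph{error at most $\nu$ at scale $(a,t)$} on $C'$ if
\[
\norm E_{C'}\le\nu at,\qquad\norm{\eta^N}_{C'}\le\nu a^2t,\qquad\norm{\Omega_L}_{C'}\le\nu a .
\]

\begin{lemma}\label{lem:init}
If $c\mu\le1$, then $K_0$ has error $O(\mu)$ at scale $(\alpha/2,\delta)$ on $C+(d+10)\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:exact}, $\Lo\Omega_L=O(\mu\alpha^2)$ on $C+(d+12)\delta$. By \eqref{eq:Cauchy} and \eqref{eq:div}, the $k$-th Fourier coefficient of $\Omega_L$ is therefore $O(\mu\alpha)\,\ee^{-s_C(k)-(d+11)\delta|k|_1}$. Lemma~\ref{lem:aver} and the second bound in \eqref{eq:div} give
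\[
\Omega_L=R_{\alpha/2}\Lo\Omega_L+S_{\alpha/2}\Omega_L=O(\mu\alpha)\quad\text{on }C+(d+10)\delta .
\]
Now \eqref{eq:frame} gives $E=O(\mu\alpha\delta)$ there.
\end{proof}

\subsection{One step of the iterative procedure}

\begin{lemma}[Iterative lemma]\label{lem:iter}
Let $0<a\le1$ and $0<t\le\delta$. Let $C''\subset C'$ be bodies with $C'+3t\subset C^*$ and
\[
\sum_{k\in Z_\omega(a)}\ee^{s_{C''}(k)-s_{C'}(k)}\le\kappa .
\]
Let $K$ be admissible, with error at most $\nu\le1/c$ at scale $(a,t)$, on $C'+3t$. Then there is a map $K^+$ with
\[
\norm{K^+-K}_{C'}\le c\nu t,\qquad\norm{\D K^+-\D K}_{C'}\le c\nu,
\]
that has error at most $c(\kappa+\nu)\nu$ at scale $(a,t)$ on $C''$.
\end{lemma}

\begin{proof}
Write $R=R_a$ and $S=S_a$. By Lemma~\ref{lem:aver} and \eqref{eq:Cauchy},
\begin{equation}\label{eq:contr}
\norm{Sf}_{C''+r}\le\kappa\norm f_{C'+r}\qquad(r\ge0).
\end{equation}

\step{Step 1: The corrections}
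Define
\[
\xi^N=\aver T^{-1}\aver{\eta^L-TR\eta^N}+R\eta^N,\qquad g=\eta^L-T\xi^N,\qquad\xi^L=Rg .
\]
Since $\eta^N$ and $g$ have zero average, $\Lo\xi^N=\eta^N-S\eta^N$ and $\Lo\xi^L=g-Sg$. On $C'+3t$ we have
\[
\xi^N,\ g,\ \Lo\xi^L=O(\nu at),\qquad\Lo\xi^N=O(\nu a^2t),\qquad\xi^L=O(\nu t).
\]

\step{Step 2: The intermediate parameterization}
All estimates in this step are on $C'+2t$. By \eqref{eq:red1} and Cauchy's estimate, $\cX_L=O(\nu a)$. Hence $\Lo K$, $\Lo L$, $\Lo B$ and $\cX_N$ are $O(1)$, and Lemma~\ref{lem:geo} gives
\[
L^\top\Omega\cX_N=O(\nu a),\qquad N^\top\Omega\cX_N=T+O(\nu a).
\]
The map $\bar K=K+N\xi^N$ takes values in $\cU_0$. Its tangent frame satisfies $\bar L-L=O(\nu a)$, so $\Omega_{\bar L}=O(\nu a)$. By Taylor's formula, its error is
\[
\bar E=E+\cX_N\xi^N+N\Lo\xi^N+O(\nu^2a^2t^2)=O(\nu at).
\]
Projecting with \eqref{eq:sym}, we obtain
\begin{equation}\label{eq:proj}
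L^\top\Omega\bar E=S\eta^N+O(\nu^2a^2t),\qquad N^\top\Omega\bar E=-g+O(\nu^2a^2t).
\end{equation}
In particular,
\begin{equation}\label{eq:etabar}
\bar\eta^N:=\bar L^\top(\Omega\circ\bar K)\bar E=S\eta^N+O(\nu^2a^2t).
\end{equation}
Let $F=\bar E+L\,\Lo\xi^L$. By \eqref{eq:sym} and \eqref{eq:proj}, $L^\top\Omega F=S\eta^N$ and $N^\top\Omega F=-Sg$, up to terms $O(\nu^2a^2t)$. So \eqref{eq:frame} and \eqref{eq:contr} give
\begin{equation}\label{eq:F}
\norm F_{C''+2t}\le c(\kappa+\nu)\nu at .
\end{equation}

\step{Step 3: The new parameterization}
Split $\xi^L=(\xi_1,\xi_2)\in\CC^d\times\CC^{n-d}$ and let $\phi=\id+\xi_1$. Since $\nu$ is small, $|\xi_1|\le t/2$ and $|\xi_2|<\delta/\sigma$. As in \cite{FH}, we define, on $C'+t$,
\[
K^+(\theta)=\Phi_{\xi_2(\theta)}\big(\bar K(\phi(\theta))\big).
\]
Then $K^+-K=O(\nu t)$ on $C'+t$, and Cauchy's estimate gives the bound for $\D K^+-\D K$. Let $M=\D_z\Phi_{\xi_2}(\bar K\circ\phi)$. Since $\Phi_s$ preserves $X_h$ and $X_p$, the chain rule gives
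\[
L^+=M\,(\bar L\circ\phi)(I+\hat\D\xi^L),\qquad E^+=M\big(\bar E\circ\phi+(\bar L\circ\phi)\,\Lo\xi^L\big).
\]
Since $\Phi_s$ is symplectic,
\begin{align}
\eta^{N+}&=(I+\hat\D\xi^L)^\top\big(\bar\eta^N\circ\phi+(\Omega_{\bar L}\circ\phi)\,\Lo\xi^L\big),\label{eq:etaplus}\\
\Omega_{L^+}&=(I+\hat\D\xi^L)^\top(\Omega_{\bar L}\circ\phi)(I+\hat\D\xi^L).\label{eq:Omplus}
\end{align}

\step{Step 4: The new errors}
On $C'+t$, Cauchy's estimate gives $\hat\D\xi^L=O(\nu)$, $\bar E\circ\phi-\bar E=O(\nu^2at)$ and $\bar L\circ\phi-L=O(\nu)$. Thus $E^+=MF+O(\nu^2at)$, and \eqref{eq:F} gives the required bound for $E^+$. From \eqref{eq:etaplus}, \eqref{eq:etabar} and \eqref{eq:contr},
\[
\norm{\eta^{N+}}_{C''+t}\le c(\kappa+\nu)\nu a^2t .
\]
By \eqref{eq:exact} for $K^+$, this implies $\Lo\Omega_{L^+}=O((\kappa+\nu)\nu a^2)$ on $C''$. By \eqref{eq:Omplus}, $\Omega_{L^+}=O(\nu a)$ on $C'$. Therefore
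\[
\Omega_{L^+}=R\,\Lo\Omega_{L^+}+S\Omega_{L^+}=O((\kappa+\nu)\nu a)\quad\text{on }C''.\qedhere
\]
\end{proof}

\subsection{Convergence of the iterative process}

\begin{proof}[Proof of Theorem~\ref{thm:KAM}]
Take a chain $(q_m)$ for $(\omega,\alpha)$ of width at most $\delta$. For $j\ge0$ put $t_j=2^{-j}\delta$ and $a_j=2^{-(j+1)^2}\alpha$, and define bodies $C_j'$ and $C_j=C'_j+3t_j$ by
\[
s_{C'_j}=s_C+5t_j|\cdot|_1+(d+2)\,q_{j^2}.
\]
Then $C\subset C_{j+1}\subset C'_j$ and $C_0\subset C+(d+10)\delta$. For $k\in Z_\omega(a_j)$, the definition of a chain gives
\[
s_{C'_j}(k)-s_{C_{j+1}}(k)\ge t_j|k|_1+(d+2)(2j+1).
\]
By \eqref{eq:div}, the pair $C_{j+1}\subset C_j'$ satisfies the hypothesis of Lemma~\ref{lem:iter} at scale $(a_j,t_j)$, with
\[
\kappa_j=c\,2^{dj}\ee^{-2(d+2)j}\le c\,16^{-j}\ee^{-j}.
\]

Suppose that $K_j$ is admissible, with error at most $\nu_j\le1/c$ at scale $(a_j,t_j)$, on $C_j$. By Lemma~\ref{lem:init} this holds for $j=0$ with $\nu_0=c\mu$. Let $K_{j+1}=K_j^+$. Passing to the scale $(a_{j+1},t_{j+1})$ multiplies the error by at most $2\cdot4^{2j+3}$, so we can take
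\[
\nu_{j+1}=c_1(\ee^{-j}+16^j\nu_j)\,\nu_j,\qquad c_1=c_1(n,\sigma).
\]
Put $x_j=64^j\nu_j$. As long as $x_j\le1$, we have $x_{j+1}\le128c_1\ee^{-j}x_j$. The products $\prod_{i<j}128c_1\ee^{-i}$ are bounded in $j$. Hence, if $\fC$ in \eqref{eq:small} is large, induction gives $\nu_j\le c\,64^{-j}\mu$, and all the $K_j$ are admissible because the bounds of Lemma~\ref{lem:iter} add up to $O(\mu\delta)$ and $O(\mu)$.

Thus $K_j$ and $\D K_j$ converge uniformly on $C$, and $E_j\to0$. The limit $K_\infty$ is invariant and admissible, and satisfies the stated bounds. Each step preserves reality and holomorphic dependence on parameters, and so does the uniform limit.
\end{proof}

\section{Proof of the optimality theorems}\label{sec:opt}

We apply Theorem~\ref{thm:KAM} to equation \eqref{eq:u} in Subsection~\ref{ss:mech}. The core of the converse is in Subsection~\ref{ss:cone}, where we construct a chain from bounds on Fourier coefficients. The last two subsections derive such bounds from each of the hypotheses. In this section $c$ and $O(\cdot)$ depend only on $d$.

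\subsection{Mechanical systems}\label{ss:mech}

If $u$ solves \eqref{eq:u}, so does $u(\cdot-\aver u)-\aver u$, which has zero average. We call this \emph{normalizing} $u$. The scaling $(\omega,\alpha,V)\mapsto(\lambda\omega,\lambda\alpha,\lambda^2V)$ changes neither $u$ nor $\cW_\omega(\alpha)$, so we may assume $|\omega|=1$ when convenient.

\begin{lemma}\label{lem:mech}
There is $c_0=c_0(d)$ with the following property. Let $\delta\le1$, $\cW_\omega(c_0\alpha)\le\delta/c_0$, and let $C$ be a body. For every complex $V$ with $\norm{\nabla V}_{C+\delta/2}<2\alpha^2\delta$, equation \eqref{eq:u} has a zero-average solution $u[V]$ with $\norm{u[V]}_C\le\delta$. It is holomorphic in $V$, real for real $V$, and $u[0]=0$.
\end{lemma}

\begin{proof}
Let $|\omega|=1$, $\alpha'=c_0\alpha$ and $\delta'=\delta/(2d+32)$. For large $c_0$ we have $\cW_\omega(\alpha')\le\delta'$, so $|k\cdot\omega|\ge\alpha'$ for $0<|k|_1<1/\delta'$. This implies $\alpha'\le1$ and, by Dirichlet's pigeonhole principle, $\alpha'=O(\delta)$.

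Take the canonical structure, with $G=I$, and $K(\theta)=(\theta,\omega)$ on $C+(d+14)\delta'$. Let $\cU=\cU_0$ be the product of the tube over $C+(d+15)\delta'$ and $\{|y|<2\}$. On $\cU$ the derivatives of $V$ of orders $1$, $2$, $3$ are $O(\alpha^2/\delta)=O(1)$. Also $B=I$, $T=I-\D^2V$, $\aver T=I$, $\eta^L=0$ and $\eta^N=\nabla V$. So Theorem~\ref{thm:KAM} applies to $(\alpha',\delta')$ and the body $C+\delta'$, with $\sigma=\sigma(d)$ and $\mu=O(c_0^{-2})$. It gives a solution with $\norm u_{C+\delta'}\le\delta'$, which we normalize.
\end{proof}

\subsection{Potentials with spectrum in a cone}\label{ss:cone}

For a Euclidean unit vector $v$, let $\Gamma_v$ and $\Gamma'_v$ be the closed convex cones of vectors whose angle with $v$ is at most $\pi/6$ and $\pi/12$, respectively. Fix a finite set $\mathcal V$ such that the cones $\Gamma'_v$, $v\in\mathcal V$, cover $\RR^d$.

Let $\omega$ be ergodic. If the Fourier spectrum of $V$ lies in $\Gamma_v\setminus\{0\}$, then \eqref{eq:u} has a unique \emph{formal solution} $\sum\hat u_k\ee^{\ii k\cdot\theta}$ with spectrum in $\Gamma_v\setminus\{0\}$, found by induction on $k\cdot v$. Each $\hat u_k$ depends on finitely many coefficients of $V$, and is the finite sum of the $k$-th coefficients of the $u_j[V]$. We introduce a third property.
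\begin{itemize}
\item $P_+(\alpha,\delta)$: if $v\in\mathcal V$ and $V$ is a trigonometric polynomial with spectrum in $\Gamma_v\setminus\{0\}$ and $\sum_l|l|_1|\hat V_l|\ee^{\delta|l|_1}\le\alpha^2\delta$, then $|\hat u_k|\le\delta\ee^{\delta|k|_1}$ for all $k$.
\end{itemize}

\begin{proposition}\label{prop:chain}
$P_+(\alpha,\delta)$ implies $\cW_\omega(\alpha/c)\le c\delta$.
\end{proposition}

\begin{proof}
If $V$ has a single mode $k$, then $\hat u_k=\ii k\hat V_k/(k\cdot\omega)^2$. So $P_+$ gives $|k\cdot\omega|\ge d^{-1/2}\alpha\ee^{-\delta|k|_1}$ for all $k\ne0$. Dividing $\alpha$ by a constant, we may assume that
\begin{equation}\label{eq:sep}
|k\cdot\omega|\ge\alpha\qquad\text{for }0<|k|_2\le2/\delta .
\end{equation}
Fix $v\in\mathcal V$ and write
\[
\Gamma=\Gamma_v,\quad Z=Z_\omega(\alpha)\cap\Gamma,\quad[x]=\delta\,v\cdot x,\quad\nu(k)=|k\cdot\omega|/\alpha,\quad\bar v=2v/\delta .
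\]
On $\Gamma$ the quantity $[x]$ is comparable with $\delta|x|_2$. By \eqref{eq:sep}, $[k]\ge1$ for $k\in Z$.

\step{Step 1: A solution with positive coefficients}
Let $\Lambda=\{l\in\Gamma\cap\ZZ^d:[l]\ge\max(1,\nu(l))\}$. By \eqref{eq:sep}, the points $(\delta l,l\cdot\omega/\alpha)\in\RR^{d+1}$ are $1$-separated. Hence $\Lambda$ has $O(R^{d+1})$ elements with $[l]\le R$. For a large $\beta=\beta(d)$, all truncations of
\[
V(x)=-\alpha^2\delta\sum_{l\in\Lambda}\frac{\ee^{-\beta[l]}}{v\cdot l}\,\ee^{\ii l\cdot x}
\]
therefore satisfy the hypothesis of $P_+$. In terms of $w_k=\ii\,\delta^{-1}\ee^{\beta[k]}\hat u_k$, equation \eqref{eq:u} reads
\begin{equation}\label{eq:rec}
\nu(k)^2w_k=\sum_{l\in\Lambda}\frac l{v\cdot l}\sum_{r\ge0}\frac1{r!}\sum_{k_1+\dots+k_r=k-l}\ \prod_{j=1}^r(\delta\,l\cdot w_{k_j}).
\end{equation}
Any $x,x'\in\Gamma$ satisfy $x\cdot x'\ge\frac12(v\cdot x)(v\cdot x')$. By induction, all $w_k$ lie in $\Gamma$. The numbers $W_k=v\cdot w_k\ge0$ satisfy $\delta\,l\cdot w_k\ge\frac12[l]W_k$, and $P_+$ gives $W_k\le\ee^{c[k]}$ for $k\in Z$.

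We claim that, for $r\ge0$ and $k,k_1,\dots,k_r\in Z$,
\begin{equation}\label{eq:super}
k-\sum_j(k_j+\bar v)\in\Gamma\quad\Longrightarrow\quad W_k\ge\nu(k)^{-2}\prod_jW_{k_j}.
\end{equation}
Let $l=k-\sum k_j\in\Gamma$. If $r=0$, then $l=k\in\Lambda$. If $r\ge1$, then $[l]\ge2r\ge r+1\ge\nu(l)$, so again $l\in\Lambda$. Now take the scalar product of \eqref{eq:rec} with $v$, keep one term, and use $([l]/2)^r\ge r!$.

\step{Step 2: A superadditive function}
For $x\in\Gamma$ let
\[
F(x)=\max\Big\{\sum_{j=1}^r\log W_{k_j}:\ r\ge0,\ k_j\in Z,\ x-\sum_j(k_j+\bar v)\in\Gamma\Big\}.
\]
Then $F(x+x')\ge F(x)+F(x')$ and $0\le F(x)\le c\delta|x|_2$. By \eqref{eq:super},
\begin{equation}\label{eq:gain}
F(k+\bar v)\ge\log W_k\ge F(k)+2\log(1/\nu(k))\qquad(k\in Z).
\end{equation}

\step{Step 3: From integer to real multiplicities}
Let $M=d+1$ and $Z_i=\{k\in Z:\nu(k)<\ee^{-M^i}\}$. Define $F_0=0$ and, for $x\in\Gamma$,
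\begin{equation}\label{eq:Fi}
F_{i+1}(x)=\sup\Big\{F_i(x_0)+\sum_{k\in Z_i}t_k\big(F_i(k)+M^i\big)\Big\},
\end{equation}
where the supremum is over all decompositions $x=x_0+\sum_{k\in Z_i}t_k(k+\bar v)$ with $x_0\in\Gamma$ and real $t_k\ge0$. The $F_i$ are nonnegative, superadditive, positively homogeneous, and nondecreasing in $i$. We claim that
\begin{equation}\label{eq:round}
F_i\le F+M^i .
\end{equation}

This holds for $i=0$. Assume it for $i$, and fix $x$ and $x_0$. Only finitely many $k$ can occur in a decomposition, and the admissible $(t_k)$ form a compact polytope defined by $t_k\ge0$ and $d$ linear equations. The sum in \eqref{eq:Fi} is largest at a vertex, so we may assume that at most $d$ of the $t_k$ are nonzero. Let $n_k=\lfloor t_k\rfloor$ and $x_1=x_0+\sum(t_k-n_k)(k+\bar v)$. The expression in braces in \eqref{eq:Fi} is at most
\[
F_i(x_1)+dM^i+\sum_kn_k\big(F_i(k)+M^i\big)\le F(x_1)+M^{i+1}+\sum_kn_k\big(F(k)+2M^i\big).
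\]
By \eqref{eq:gain}, $F(k)+2M^i\le F(k+\bar v)$ for $k\in Z_i$. By superadditivity, the right-hand side is at most $F(x)+M^{i+1}$. This proves \eqref{eq:round}.

Applying \eqref{eq:round} to large multiples of $x$, and using \eqref{eq:Fi} with a single term, we get
\begin{equation}\label{eq:Fibounds}
0\le F_i(x)\le c\delta|x|_2,\qquad F_{i+1}(k+\bar v)\ge F_i(k)+M^i\quad(k\in Z_i).
\end{equation}

\step{Step 4: The chain}
Lemma~\ref{lem:ext} provides sublinear, $c\delta$-Lipschitz functions $F^*_{i,v}$ on $\RR^d$, nonincreasing in $i$, that equal $-F_i$ on $\Gamma'_v$. If $k\in Z_i\cap\Gamma'_v$, then $k+\bar v\in\Gamma'_v$. Since $|\bar v|_2=2/\delta$, \eqref{eq:Fibounds} gives
\[
F^*_{i,v}(k)-F^*_{i+1,v}(k)\ge M^i-c\ge M^i/2\qquad\text{for }i\ge i_0(d).
\]
The functions $\tilde q_i(x)=\sum_{v\in\mathcal V}\big(F^*_{i,v}(x)+F^*_{i,v}(-x)\big)$ are seminorms, nonincreasing in $i$ and bounded by $c\delta|x|_1$. For $i\ge i_0$ they satisfy $\tilde q_i-\tilde q_{i+1}\ge M^i/2$ on $Z_\omega(\ee^{-M^i}\alpha)$.

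Put $q_m=4M\tilde q_i$ for $m=2M^i$, $i\ge i_0$, and interpolate linearly in $m$. For $2M^i\le m<2M^{i+1}$ we have $2^{-m}\le\ee^{-M^i}$, so $q_m-q_{m+1}\ge1$ on $Z_\omega(2^{-m}\alpha)$. With $m_0=2M^{i_0}$, the sequence $(q_m)_{m\ge m_0}$ is a chain for $(\omega,2^{-m_0}\alpha)$ of width $O(\delta)$.
\end{proof}

\subsection{Sharpness of the threshold}

Below we write a complex potential as $V=V_1+\ii V_2$ with $V_1,V_2$ real. On any body, the norms of $\nabla V_1$ and $\nabla V_2$ are at most that of $\nabla V$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
For the first implication, Lemma~\ref{lem:mech} gives $P_2$ directly. It gives $P_1$ if we take $C=[-\delta/2,\delta/2]^d$ and apply Cauchy's estimate to $\ep\mapsto u[\ep V]$.

For the second, by Proposition~\ref{prop:chain} it suffices to deduce $P_+(\alpha/5,2\delta)$ from $P_i(\alpha,\delta)$. So let $V$ be a trigonometric polynomial with spectrum in $\Gamma_v\setminus\{0\}$ and $\sum|l|_1|\hat V_l|\ee^{2\delta|l|_1}\le\alpha^2\delta/10$.

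Assume $P_1$. For $\theta\in\TT^d$, the polynomial $\zeta\mapsto u_j[V_1+\zeta V_2](\theta)$ has degree at most $j$ and is bounded by $5^{-j}\delta$ on $[-1,1]$. By Bernstein's inequality, its value at $\zeta=\ii$ is bounded by $(1+\sqrt2)^j5^{-j}\delta\le2^{-j}\delta$. Summing over $j$ gives $|\hat u_k|\le\delta$.

Assume $P_2$. For $R>0$, apply it to the body $[-R,R]v+[-\delta,\delta]^d$ and the real potential
\[
V_R(x)=\sum_l\ee^{-R\,l\cdot v}\big(\hat V_l\,\ee^{\ii l\cdot x}+\overline{\hat V_l}\,\ee^{-\ii l\cdot x}\big),
\]
and call the solution $u_R$. As $R\to\infty$, $V_R(\cdot-\ii Rv)\to V$ locally uniformly. By Montel's theorem, a subsequence of $u_R(\cdot-\ii Rv)$ converges to a solution $U$ for $V$, with $|U|\le\delta$ for $\operatorname{Im}\theta\in[0,\infty)v+(-\delta,\delta)^d$. This bound forces $\hat U_k=0$ when $k\cdot v<0$.

Let $b>0$ be the minimum of $l\cdot v$ over the spectrum of $V$. By \eqref{eq:u}, the spectrum of $U-\aver U$ lies in $\{k\cdot v\ge b\}$, and this function solves \eqref{eq:u} for $V(\cdot+\aver U)$. Induction on $\lfloor k\cdot v/b\rfloor$ identifies it with the formal solution for that potential, that is, $\hat U_k=\hat u_k\ee^{\ii k\cdot\aver U}$ for $k\ne0$. Hence $|\hat u_k|\le\delta\ee^{\delta|k|_1}$.
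\end{proof}

\subsection{Necessity of the arithmetic condition}

We need the following known uniqueness property (compare \cite{FGS}).

\begin{lemma}\label{lem:uniq}
Let $\omega$ be ergodic and $V$ real. If $u,u'$ are real solutions of \eqref{eq:u} with $|\D u|,|\D u'|<1$ on $\TT^d$, then $u'=\theta_0+u(\cdot+\theta_0)$ for some $\theta_0\in\RR^d$.
\end{lemma}

\begin{proof}
By \eqref{eq:exact} both tori are Lagrangian. They are thus graphs of closed one-forms $y,y'$, with constant energies $e,e'$, and
\[
\tfrac12|y-y'|_2^2=e'-e+y\cdot(y-y').
\]
The time average of this function along an orbit of the first torus is $e'-e+\omega\cdot\aver{y-y'}$. By symmetry, its average along an orbit of the second is the opposite number. So both vanish, and $y=y'$ by equidistribution. Then $(\id+u)^{-1}\circ(\id+u')$ commutes with the linear flow, and is a translation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:iff}]
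Lemma~\ref{lem:mech} shows that (i) implies (ii) and (iii). In each converse we first prove that
\begin{equation}\label{eq:lin}
\inf_{k\ne0}\ee^{t|k|_1}|k\cdot\omega|>0\qquad\text{for every }t>0 .
\end{equation}

\step{Proof that {\rm(ii)} implies {\rm(i)}}
We use the polynomial dependence on $V$, in the spirit of \cite{PM}. The first order in $\ep$ of \eqref{eq:u}, for $\hat V_l=\ee^{-t|l|_1}$, gives \eqref{eq:lin}. Fix $\delta\le1$, and let $X$ be the Banach space of real zero-average $V$ with norm $\norm{\nabla V}_\delta$. By \eqref{eq:lin}, each $u_j$ is a continuous homogeneous polynomial from $X$ to $C^0(\TT^d)$. After normalizing, (ii) shows that the closed sets
\[
\{V\in X:\ \norm{u_j[V]}_{C^0}\le m^j\text{ for all }j\},\qquad m=1,2,\dots,
\]
cover $X$. By Baire's theorem one of them contains a closed ball, with centre $V_0$ and radius $r>0$.

For $\norm{\nabla V}_\delta\le r$, the polynomial $\zeta\mapsto u_j[V_0+\zeta V]$ is bounded by $m^j$ on $[-1,1]$. Its coefficient of $\zeta^j$ is $u_j[V]$, which is bounded by $(2m)^j$ by Chebyshev's inequality. So $P_1(\alpha,\delta)$ holds with $\alpha^2=r/2m$, and $\cW_\omega(\alpha/c)\le c\delta$. Since $\delta$ is arbitrary, (i) follows.

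\step{Proof that {\rm(iii)} implies {\rm(i)}}
Let $|\omega|=1$. We pass to nearby Diophantine vectors, for which complex potentials can be treated, and then use the real solutions to improve the bounds on the complex ones.

\step{Step 1: Proof of \eqref{eq:lin}}
Apply (iii) to $C=[-1,1]^d$, a small $\delta$, and $V=b\cos(k\cdot x)$ with $b=\ep|k|_1^{-1}\ee^{-(1+\delta)|k|_1}$. Translating $u$ orthogonally to $k$ gives a solution with the same average. By Lemma~\ref{lem:uniq}, $u$ is invariant under these translations. Cauchy's estimate and \eqref{eq:u} give
\[
c\,\delta^{-1}(k\cdot\omega)^2\ge\norm{\Lo^2u}_{1-\delta}\ge b\sinh\big((1-2\delta)|k|_1\big).
\]
Since $\delta$ is arbitrary and $\ep$ does not depend on $k$, \eqref{eq:lin} follows.

\step{Step 2: Diophantine approximants}
For small $\eta>0$, a measure estimate provides $\omega'=\omega'(\eta)$ with $|\omega'-\omega|\le\eta$ and $|k\cdot\omega'|\ge c^{-1}\eta|k|_1^{-d}$ for all $k\ne0$. Thus $Q_{\omega'}(a)\ge(\eta/ca)^{1/d}$. Moreover, each $k\in Z_{\omega'}(\eta^{1/3})$ satisfies $|k|_1\ge\eta^{-2/3}$ or $|k\cdot\omega|<2\eta^{1/3}$, so \eqref{eq:lin} gives $Q_{\omega'}(\eta^{1/3})/\log(1/\eta)\to\infty$. In the sum in \eqref{eq:WQ}, use the latter bound for the $O(\log(1/\eta))$ terms with argument at least $\eta^2$, and the former for the rest. We obtain
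\[
\cW_{\omega'}(\eta^{1/3})\to0\qquad(\eta\to0).
\]

We claim that for every $C$ and $\delta$ there is $\ep>0$ for which (iii) holds for $\omega'$, for all small $\eta$. Apply (iii) for $\omega$ to the body $C+\delta/2$, with a number $\delta_1\ll\delta$ in place of $\delta$. If $\delta_1$ and $\ep$ are small enough, the resulting torus is as $C^1$-close to $(\theta,\omega)$ on $C+\delta/4$ as we wish. So it satisfies $H_1$ and $H_2$ there, uniformly in $V$. Its invariance error for the frequency $\omega'$ is $\D K(\omega-\omega')=O(\eta)$. Theorem~\ref{thm:KAM}, with $\alpha=\eta^{1/3}$, applies with $\mu\to0$ and proves the claim.

\step{Step 3: Complex potentials}
Suppose that (i) fails. Then we can fix an arbitrarily small $w>0$ with $\cW_\omega(\alpha)>w$ for all $\alpha$. Since $\omega'$ is Diophantine, there is $a=a(\eta)$ such that
\begin{equation}\label{eq:choice}
\cW_{\omega'}(a)\le w<\cW_{\omega'}(2a).
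\end{equation}
We have $a\to0$ as $\eta\to0$. Otherwise, chains of width at most $w$ for $(\omega',a_*)$, with $a_*>0$ fixed, would accumulate on a chain for $(\omega,a_*)$, because the inequality defining $Z_\omega$ is strict.

For $v\in\mathcal V$ let $C_v$ be the body with support function $s(k)=\max\{|k\cdot v|,\frac12|k|_2\}$. Note that $s(k)=k\cdot v$ on $\Gamma_v$. Apply Lemma~\ref{lem:mech} to $\omega'$, the body $\frac12C_v$, and the pair $(a/c_0,c_0w)$. As $w$ is small, we get solutions $u[V]$ with $|u|,|\D u|<1$ on $\TT^d$, holomorphic in the ball $\norm{\nabla V}_{C_v}<2wa^2/c_0$.

Fix a small $\delta>0$. For small $\eta$, Step 2 and Lemma~\ref{lem:uniq} show that $|\hat u_k|\le\delta\ee^{-s(k)}$ whenever $V$ is a real trigonometric polynomial with $\norm{\nabla V}_{C_v+\delta}<2wa^2/c_0$. Let now $V$ be a complex one with $\norm{\nabla V}_{C_v+\delta}\le wa^2/(c_0R)$, where $R>1$. The $k$-th coefficient of $u[V_1+\zeta V_2]$ is holomorphic in $|\zeta|<R$. It is bounded by $1$ there, and by $\delta\ee^{-s(k)}$ for real $\zeta$. Choose $R=R(\delta)$ so that the diameter of the upper half-disc has harmonic measure at least $1-\delta$ at $\zeta=\ii$. The two-constants theorem gives, for $u=u[V]$,
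\[
|\hat u_k|\le\big(\delta\ee^{-s(k)}\big)^{1-\delta}\le2\delta\,\ee^{-s(k)+\delta|k|_1}.
\]

Apply this to $V(\cdot+\ii v)$, where $V$ has spectrum in $\Gamma_v\setminus\{0\}$. The solution is then the sum of its Lindstedt series, so its coefficients are those of the formal solution for $V$ multiplied by $\ee^{-k\cdot v}$. We conclude that $\omega'$ satisfies $P_+(\lambda a,2\delta)$, with $\lambda\in(0,1)$ independent of $\eta$. Proposition~\ref{prop:chain}, \eqref{eq:choice} and \eqref{eq:WQ} give
\[
w<\cW_{\omega'}(2a)\le c\delta+\frac{\lceil\log_2(2c/\lambda)\rceil}{Q_{\omega'}(2a)} .
\]
The last term tends to $0$ with $\eta$, since $\omega$ is ergodic and $a\to0$. So $w\le c\delta$ for every small $\delta$, a contradiction.
\end{proof}

\section{Comparison with Bruno's condition}\label{sec:Bruno}

Here we prove Theorem~\ref{thm:Bruno}. We start with a lemma that creates one near-resonance in a prescribed direction. Let $\mathcal D$ be the dense set of $\omega\in\RR^d$ with $\inf_{k\ne0}|k|_1^{d+1}|k\cdot\omega|>0$.

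\begin{lemma}\label{lem:add}
Let $\omega\in\mathcal D$, let $v\perp\omega$ be a unit vector, and let $b>0$, $0<\ep<1$. There are a primitive $l\in\ZZ^d$ and $\omega'\in\mathcal D$ such that
\[
|\omega'-\omega|<\ep,\qquad|l|_2>1/\ep,\qquad\big|l/|l|_2-v\big|<\ep,\qquad l\cdot\omega'=2^{1-\lfloor b|l|_2\rfloor},
\]
and $|k\cdot\omega'|\ge\min\{(1-\ep)|k\cdot\omega|,\ \ee^{-\sqrt{|k|_1}}\}$ for all $k\in\ZZ^d\setminus\ZZ l$.
\end{lemma}

\begin{proof}
Let $r>0$ be small and $R=r^{-1/(d+3)}$. Constants may depend on $\omega$. Since $\omega\in\mathcal D$, every $\omega'$ in the Euclidean ball of radius $r$ around $\omega$ satisfies
\begin{equation}\label{eq:low}
|k\cdot\omega'|\ge(1-\ep)|k\cdot\omega|\qquad(|k|_1\le R).
\end{equation}
Let $l$ be the primitive vector on the ray through an integer point nearest to $r^{-2}v$. Then $|l|_2=O(r^{-2})$, and $l^\perp$ passes within $O(r^2)$ of $\omega$. By \eqref{eq:low}, $|l|_1>R$. Hence the hyperplane $\{\omega':l\cdot\omega'=2^{1-\lfloor b|l|_2\rfloor}\}$ meets the ball in a disc of radius at least $r/2$.

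If $k\notin\ZZ l$, the component of $k$ orthogonal to $l$ has length at least $1/|l|_2$. So the inequality $|k\cdot\omega'|<r^4|k|_1^{-d-1}$ holds on a proportion $O(r|k|_1^{-d-1})$ of the disc. For small $r$, some point $\omega'$ of the disc avoids all these sets. It belongs to $\mathcal D$. For $k\notin\ZZ l$ with $|k|_1>R$ it satisfies $|k\cdot\omega'|\ge|k|_1^{-5d-13}\ge\ee^{-\sqrt{|k|_1}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Bruno}]
The number of $m\ge0$ with $Q_\omega(2^{-m})\le2^j$ is $\log_2\Psi(2^j)+O(1)$. So Bruno's condition is equivalent to
\begin{equation}\label{eq:Bruno}
\sum_{m\ge0}1/Q_\omega(2^{-m})<\infty,
\end{equation}
and the first assertion follows from \eqref{eq:WQ}.

\step{Step 1: Two frequencies}
Let $d=2$, and let $(q_m)$ be a chain of width $w$ for some $\alpha$. Take $v\perp\omega$ with $|v|_1=1$. Let $k_m$ be a shortest element of $Z_\omega(2^{-m}\alpha)$, and write $k_m=t_mv+r_m$ with $r_m$ parallel to $\omega$. Then $r_m\to0$, and
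\[
1\le(q_m-q_{m+1})(k_m)\le|t_m|\,(q_m-q_{m+1})(v)+2w|r_m|_1 .
\]
For large $m$ this gives $1/|k_m|_1\le4(q_m-q_{m+1})(v)$. The right-hand side telescopes, and \eqref{eq:Bruno} follows.

\step{Step 2: Construction of $\omega$ for $d\ge3$}
Split the indices $j\ge1$ into consecutive generations $g=1,2,\dots$, of sizes $N_g=\lceil g^{1/4}\rceil$, and let $b_g=g^{-5/4}$. Start from any $\omega_0\in\mathcal D$. At the beginning of generation $g$, choose $N_g$ lines orthogonal to the current vector, with mutual angles at least $\pi/N_g$. This is possible because $d\ge3$. For each line in turn, apply Lemma~\ref{lem:add} to $\omega_{j-1}$, with $b=b_g$, $\ep=\ep_j$, and $v$ along the projection of the line on $\omega_{j-1}^\perp$. Call the result $(l_j,\omega_j)$, and put $m_j=\lfloor b_g|l_j|_2\rfloor$ and $m_0=0$.

If the $\ep_j$ are chosen successively small enough, then $\omega_j$ converges to a vector $\omega$, as close to $\omega_0$ as we wish, and:
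\begin{itemize}
\item[(a)] $m_j\ge2m_{j-1}+4$, $|l_j|_1\ge m_{j-1}^2$, and $2^{-m_j}\le l_j\cdot\omega<2^{2-m_j}$;
\item[(b)] the lines $\RR l_j$ of generation $g$ have mutual angles at least $2/N_g$;
\item[(c)] for some $\gamma>0$, $|k\cdot\omega|\ge\gamma\ee^{-\sqrt{|k|_1}}$ for all $k\notin\bigcup_j\ZZ l_j$.
\end{itemize}
By (a), $l_j\in Z_\omega(2^{-m})$ for $m_{j-1}\le m\le m_j-2$. These values of $m$ contribute at least $b_g/(2\sqrt d)$ to the series \eqref{eq:Bruno}. Since $\sum_gN_gb_g=\infty$, $\omega$ is not a Bruno vector.

\step{Step 3: A chain for $\omega$}
Let $e_j=l_j/|l_j|_2$ and $r_g=\sum_{i\ge g}b_i\ge4g^{-1/4}$. For $j$ in generation $g$, define
\[
\tilde q_j(x)=\max\big\{r_{g+1}|x|_2,\ \ r_g|e_i\cdot x|\ \ (i\ge j,\ i\text{ in generation }g)\big\}.
\]
These seminorms decrease to $0$. By (b), distinct $i,j$ in generation $g$ satisfy
\[
|e_i\cdot e_j|\le\cos(2/N_g)\le1-N_g^{-2}\le1-\frac1{4g}\le\frac{r_{g+1}}{r_g}.
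\]
Hence $\tilde q_j(l_j)-\tilde q_{j+1}(l_j)\ge b_g|l_j|_2\ge m_j$. Put $q_{m_{j-1}}=\tilde q_j$ and interpolate linearly in $m$.

Let $m_{j-1}\le m<m_j$ and $k\in Z_\omega(2^{-m})$. If $k\in\ZZ l_j$, then $q_m(k)-q_{m+1}(k)\ge1$. By (a), $k$ is not a multiple of any $l_i$ with $i<j$. In all other cases, (a) or (c) gives $|k|_1\ge(m+1)^2/c$, with $c$ independent of $m$. Therefore the seminorms
\[
q_m+c\,|\cdot|_1\sum_{i>m}i^{-2},\qquad m\ge m_*,
\]
form a chain for $(\omega,2^{-m_*})$. Its width tends to $0$ as $m_*\to\infty$, so $\omega$ is convex Bruno.
\end{proof}

\appendix

\section{An auxiliary lemma to extend concave functions}\label{app}

The cones $\Gamma'_v\subset\Gamma_v$ are those of Subsection~\ref{ss:cone}.

\begin{lemma}\label{lem:ext}
Let $f:\Gamma_v\to\RR$ be superadditive and positively homogeneous, with $0\le f(x)\le b|x|_2$. Then
\[
f^*(x)=\inf_{y\in\Gamma_v}\big(4b|x-y|_2-f(y)\big)
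\]
is sublinear and $4b$-Lipschitz on $\RR^d$, and $f^*=-f$ on $\Gamma'_v$. For fixed $b$, increasing $f$ decreases $f^*$.
\end{lemma}

\begin{proof}
The expression under the infimum is at least $-b|x|_2$. It is jointly sublinear in $(x,y)$ and $4b$-Lipschitz in $x$. So it only remains to show that $f(y)\le f(x)+4b|x-y|_2$ for distinct $x\in\Gamma'_v\setminus\{0\}$ and $y\in\Gamma_v$.

Let $t=4|x-y|_2/|x|_2$ and $z=x+(x-y)/t$. Then $|z-x|_2=|x|_2/4\le|x|_2\sin(\pi/12)$, so $z\in\Gamma_v$. Since $(1+t)x=y+tz$, we get $f(y)\le(1+t)f(x)\le f(x)+4b|x-y|_2$.
\end{proof}

\end{document}
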